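\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cG}{\mathcal G}
\newcommand{\cX}{\mathcal X}
\newcommand{\Aa}{A_{\rm app}}
\newcommand{\wa}{w_{\rm app}}
\newcommand{\jl}{j_{\rm lin}}
\newcommand{\tA}{\widetilde A}

\begin{document}

\title[The sharp time scale of the non-relativistic limit]{The sharp time scale of the non-relativistic limit for the Vlasov-Maxwell system near stable equilibria}
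\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine for how long the Vlasov-Poisson system approximates the relativistic Vlasov-Maxwell system on the torus, near a Penrose stable equilibrium, when the speed of light $c$ tends to infinity and the size $\delta$ of the perturbation stays fixed. The answer is $\delta^{-1}(\log c)^2$. Every small Landau damped solution is approximated in Sobolev spaces up to a small multiple of this time, with no preparation of the electromagnetic field. Conversely, near the Maxwellian there are analytic data, independent of $c$, whose Vlasov-Poisson density is identically one, and whose Vlasov-Maxwell density becomes arbitrarily large in a fixed Sobolev space within a larger multiple of this time. Preparing the data to any finite order in $1/c$ only changes the constants. The cause is a cascade of plasma echoes fed by an undamped light wave.
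\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We are interested in the limit of large speed of light $c$ for the relativistic Vlasov-Maxwell system. With $\eps=1/c$, it reads
\begin{equation}\label{VM}
\left\{\begin{aligned}
&\pa_tf^\eps+\hat v\cdot\na_xf^\eps+(E^\eps+\eps\hat v\times B^\eps)\cdot\na_vf^\eps=0,\\
&\eps\pa_tB^\eps+\na_x\times E^\eps=0,\qquad \na_x\cdot E^\eps=\rho(f^\eps)-1,\\
&-\eps\pa_tE^\eps+\na_x\times B^\eps=\eps j(f^\eps),\qquad \na_x\cdot B^\eps=0.
\end{aligned}\right.
\end{equation}
The position $x$ lies in $\T^3=(\R/2\pi\Z)^3$, whose measure we normalize to one. The momentum $v$ lies in $\R^3$, and
\[
\hat v=\frac v{\sqrt{1+\eps^2|v|^2}},\qquad \rho(f)=\int f\,dv,\qquad j(f)=\int\hat vf\,dv .
\]
Setting $\eps=0$ gives the Vlasov-Poisson system
\begin{equation}\label{VP}
\pa_t\bar f+v\cdot\na_x\bar f+\bar E\cdot\na_v\bar f=0,\qquad \bar E=\na_x\Delta^{-1}(\rho(\bar f)-1).
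\end{equation}

\begin{remark}
Global regularity for large data on $\R^3$ is the subject of the recent preprint \cite{OAI}. We do not use it. Existence on the time intervals below is part of our conclusions.
\end{remark}

Convergence on bounded time intervals is due to Asano and Ukai \cite{AU}, Degond \cite{Deg} and Schaeffer \cite{Sch}. On longer intervals, stability matters. Near an unstable homogeneous equilibrium, Han-Kwan and Nguyen \cite{HKN} found perturbations of size $c^{-p}$ that reach order one in time $O(\log c)$. Near a stable one, Han-Kwan, Nguyen and Rousset \cite{HKNR} controlled perturbations of size $\delta$ in $H^n$, $n\ge6$, up to times of order $\min(c,\delta^{-2/(2n+5)})$. For data that are well prepared to high order, they reached $\min(c^p,\delta^{-1/(n+3)})$ with $p$ arbitrary. These intervals grow with $c$ only if $\delta$ tends to zero.

In the non-relativistic limit of a given plasma, $\delta$ is fixed. The limit system is then understood for all times: small analytic or Gevrey perturbations of a stable equilibrium are Landau damped, by the theorem of Mouhot and Villani \cite{MV} and its extensions \cite{BMM,GNR,IPWW}. One might therefore expect the approximation to last for a power of $c$. On $\R^3$, for the linearized equations with Newtonian transport at the Poisson equilibrium, Smith \cite{Smi} even proved that it is uniform in time. We show that this expectation is false for the nonlinear problem on the torus, and we find the correct time scale.

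Let $\jb v=(1+|v|^2)^{1/2}$ and $\|u\|_{H^n_\lambda}=\sum_{|\alpha|\le n}\|e^{\lambda\jb v^{1/2}}\pa^\alpha_{x,v}u\|_{L^2}$. Throughout the paper, the equilibrium $\mu(v)$ is
\begin{itemize}
\item \emph{radial}, non-negative, and of integral one;
\item \emph{smooth and decaying}: $\mu\in H^n_4$ for every $n$;
\item \emph{Penrose stable}: with $\widehat\mu(\eta)=\int e^{-i\eta\cdot v}\mu\,dv$,
\begin{equation}\label{Pen}
\inf_{k\in\Z^3\setminus\{0\},\ \operatorname{Re}z\ge0}\Big|1+\int_0^\infty e^{-zt}\,t\,\widehat\mu(kt)\,dt\Big|>0 .
\end{equation}
\end{itemize}
The Maxwellian satisfies these assumptions.

\subsection{Main results}

Our first result applies to every small solution of \eqref{VP} whose field decays fast enough.

\begin{definition}
Fix an integer $N\ge4$. A global solution of \eqref{VP} with datum $f_0$ is \emph{$\delta$-damped} if $\iint f_0=1$, $\iint vf_0=0$, and
\[
\|f_0-\mu\|_{H^{N+7}_4}\le\delta,\qquad \|\bar E(t)\|_{H^{N+7}}\le\delta\jb t^{-N-10}\quad\text{for }t\ge0 .
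\]
\end{definition}

The Landau damping theorems quoted above give this decay, up to a constant factor, for small Gevrey perturbations of an analytic $\mu$.

\begin{theorem}[Validity]\label{thm1}
Let $N\ge4$ and $M_0>0$. There are $\delta_0,\kappa,b>0$ depending only on $\mu$ and $N$, and $\eps_0,C>0$ depending also on $M_0$, such that the following holds for $\delta\le\delta_0$ and $\eps\le\eps_0$. Let $(\bar f,\bar E)$ be $\delta$-damped. Let $E_*,B_0$ be divergence free, of zero mean, with $\|(E_*,B_0)\|_{H^N}\le M_0$. If $T\ge1$ and $T^be^{\kappa\sqrt{\delta T}}\le\eps^{-1/2}$, then the solution of \eqref{VM} with data $(f_0,\bar E(0)+E_*,B_0)$ exists on $[0,T]$, and
\begin{equation}\label{main1}
\sup_{[0,T]}\|f^\eps-\bar f\|_{H^N_1}\le C\eps\,T^be^{\kappa\sqrt{\delta T}} .
\end{equation}
In particular the error is $O(c^{-1/2})$ up to the time $\min\big(c^{1/(4b)},(\log c)^2/(16\kappa^2\delta)\big)$.
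\end{theorem}

Our main result says that this time cannot be improved. Fix a radial function $\psi\ge0$ of integral one, lying in every $H^n_4$, such that $\widehat\psi$ is non-negative and supported in the closed unit ball. One can take a multiple of $|\widehat\chi|^2$, where $\chi\ge0$ is a radial bump function of Gevrey class $3/2$ supported in $\{|\eta|\le1/2\}$. Set $\mu_\delta=(1-\delta)\mu+\delta\psi$ and
\begin{equation}\label{fbar}
\bar f_\delta(t,x,v)=\mu_\delta(v)+\delta\psi(v)\cos\big(x_1-(t+1)v_1\big).
\end{equation}
This function is non-negative, and it is analytic if $\mu$ is. It solves the free transport equation, and $\rho(\bar f_\delta)=1$ for $t\ge0$ because of the support of $\widehat\psi$. It is thus a $C\delta$-damped solution of \eqref{VP}, with $\bar E\equiv0$. We add a light wave to it:
\begin{equation}\label{data}
f^\eps(0)=\bar f_\delta(0),\qquad E^\eps(0)=\cE(x_1)e_2,\qquad B^\eps(0)=0 .
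\end{equation}
Here $\cE$ belongs to the Banach space $\cX$ of real analytic functions $\sum_{k\ge1}\cE_k\cos(kx_1)$ with $\sum e^{k/25}|\cE_k|<\infty$.

\begin{theorem}[Breakdown]\label{thm2}
There are $\delta_0,C_0>0$ and exponents $\nu_q>0$, $q=0,1,2,\dots$, such that the following holds for $0<\delta\le\delta_0$. Call the pair $(\cE,c)$ \emph{$q$-unstable} if the solution of \eqref{VM}, \eqref{data} is smooth on $[0,T]$ for some $T\le C_0(q+1)^2\delta^{-1}(\log c)^2$, and
\begin{equation}\label{main2}
\Big|\int_{\T^3}\rho(f^\eps)(T,x)e^{-ikx_1}dx\Big|>(\log c)^{-\nu_q}\quad\text{for some integer }k\ge\tfrac13\log c .
\end{equation}
\begin{enumerate}
\item[(i)] For every $\cE$ in a residual subset of $\cX$, the pair $(\cE,c)$ is $0$-unstable for arbitrarily large values of $c$.
\item[(ii)] For every $q\ge1$ and every sufficiently large $c$, there is a field $\cE=h\cos(nx_1)$, with $0<h\le c^{-q}$ and $n\le2(q+1)\log c$, such that $(\cE,c)$ is $q$-unstable.
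\end{enumerate}
\end{theorem}

By \eqref{main2}, $\|\rho(f^\eps)(T)-1\|_{H^s}\ge3^{-s}(\log c)^{s-\nu_q}$ for all $s\ge0$. Taking $N=s>\nu_0$ in Theorem \ref{thm1}, we obtain the following dichotomy for data that do not depend on $c$.

\begin{corollary}
There are $s,c_0,C_0>0$ such that, for all small $\delta$ and all $\cE$ in a residual subset of $\cX$,
\begin{align*}
\lim_{c\to\infty}\ \sup_{t\le c_0\delta^{-1}(\log c)^2}\|\rho(f^\eps)(t)-1\|_{H^s}&=0,\\
\limsup_{c\to\infty}\ \sup_{t\le C_0\delta^{-1}(\log c)^2}\|\rho(f^\eps)(t)-1\|_{H^s}&=\infty .
\end{align*}
The suprema are taken within the interval of existence of the smooth solution.
\end{corollary}

\begin{remark}
We make three comments.
\begin{itemize}
\item Nonlinear Landau damping has no analogue for \eqref{VM} that is uniform in $c$. However small the analytic data, the density obeys no $H^s$ bound independent of $t$ and $c$.
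\item The datum $\bar f_\delta(0)$ is even in $v_2$ and in $v_3$, so it carries no transverse current or odd transverse moment. The data in (ii) are therefore well prepared in the sense of \cite{HKNR}, to an order that tends to infinity with $q$. Hence some restriction in terms of $\delta$ is necessary in the polynomial time intervals of \cite{HKNR}.
\item Theorem \ref{thm2} concerns the particular solutions \eqref{fbar}. In $L^2$ it gives a separation of size $(\log c)^{-\nu_q}$, which excludes every algebraic rate of convergence. We do not prove a separation of order one in $L^2$.
\end{itemize}
\end{remark}

The time scale comes from plasma echoes. A damped solution carries filaments of amplitude $\delta$. Through them, a density perturbation of wave number $k+1$ at time $kt/(k+1)$ produces one of wave number $k$ at time $t$, multiplied by a factor of order $\delta t/k^2$. The best chains available at time $t$ have about $\sqrt{\delta t}$ links, and they amplify by $e^{C\sqrt{\delta t}}$. Theorem \ref{thm1} holds because nothing grows faster. For \eqref{VP} with analytic data the chains are harmless, since their input decays exponentially in time. Light, however, does not disperse on a torus. A standing wave exerts a mean force of size $c^{-2}$, the ponderomotive force of \cite{GM}. This force does not decay, and it feeds the chains at all times.

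Echo chains were identified in \cite{MV} and first constructed for the nonlinear equation by Bedrossian \cite{Bed}. Field-free backgrounds of the form \eqref{fbar}, and the gain per echo around them, are due to Zillinger \cite{Zil}. Luo \cite{Luo} recently built infinitely many nonlinear cascades at Gevrey-3 regularity. In those works the chain starts from a high frequency seed placed in the initial distribution. Here the distribution is fixed and contains no seed.

The main difficulty in Theorem \ref{thm2} is that the nonlinear errors travel along faster chains than the signal does. We use a bootstrap argument in the spirit of Guo and Strauss \cite{GS}, with two bounds on the amplification, one for early sources and one for late sources. We then choose the wave number of the light in a window where the signal stays ahead of the errors. This explains the numerical constants in Section \ref{sec6}.

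Sections \ref{sec2} and \ref{sec3} contain tools common to both theorems. Theorem \ref{thm1} is proved in Sections \ref{sec4} and \ref{sec5}, and Theorem \ref{thm2} in Section \ref{sec6}. A calculus lemma is deferred to the appendix.

\section{Preliminaries}\label{sec2}

We use the classical local theory for \eqref{VM} at fixed $\eps$ (see \cite{Wol,Deg}). For $N\ge4$, data in $H^N_4\times H^N\times H^N$ give a unique local solution in this space. It continues as long as its $H^N_1\times H^N\times H^N$ norm is bounded, it keeps any additional smoothness, and it depends continuously on the data on compact time intervals. The weights cause no difficulty in the energy method, because the force and its $v$ derivatives are bounded in $v$.

The mean of $B^\eps$ is conserved and vanishes in both theorems. We may therefore write
\[
E^\eps=-\na\phi-\eps\pa_tA,\qquad B^\eps=\na\times A,\qquad \na\cdot A=0,\qquad \int A(0)\,dx=0 .
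\]
With $\mathbb P$ the Leray projector and $j=j(f^\eps)$,
\[
-\Delta\phi=\rho(f^\eps)-1,\qquad \Box A:=\eps^2\pa_t^2A-\Delta A=\eps\mathbb Pj .
\]
Put $a(t)=\eps\int A\,dx$ and $A_{\ne}=A-\int A\,dx$. The energy estimate for the wave equation, and its spatial mean, give
\begin{equation}\label{wave}
\|A_{\ne}(t)\|_{H^{N+1}}\lesssim\|(\eps\pa_tA,\na A)(0)\|_{H^N}+\int_0^t\|j\|_{H^N}\,ds,\qquad a''=\int j\,dx .
\end{equation}

The force $-\eps\pa_tA$ is not small. We remove it by passing to the canonical momentum $p=v+\eps A$, which is the nonlinear form of the shift used in \cite{HKN,HKNR}. Let
\[
F(t,x,p)=f^\eps(t,x,p-\eps A),\qquad K(v)=\eps^{-2}\big(\sqrt{1+\eps^2|v|^2}-1\big),
\]
so that $\na K(v)=\hat v$. Then $\rho(F)=\rho(f^\eps)$ and
\begin{equation}\label{Ham}
\pa_tF+\{H,F\}=0,\qquad H=K(p-\eps A)+\phi,\qquad \{H,F\}=\na_pH\cdot\na_xF-\na_xH\cdot\na_pF .
\end{equation}

For $w$ of total mass zero we write $E[w]=\na\Delta^{-1}\rho(w)$. A subscript $k$ denotes a Fourier coefficient in $x$. Source terms are measured in the norm
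\[
\|R\|_Y=\|\jb p^2R\|_{L^2_pH^{N-1}_x}\gtrsim\Big(\sum_k\jb k^{2N-2}\|R_k\|_{L^1_p}^2\Big)^{1/2}.
\]

Finally, for $k\neq0$ let $L_k$ be the convolution on $\R_+$ with $t\,\widehat\mu(kt)$. This kernel has $L^1$ norm $O(|k|^{-2})$. By the Paley-Wiener theorem \cite[Chapter 2, Theorem 4.1]{GLS}, a kernel in $L^1(\R_+)$ whose Laplace transform omits the value $-1$ on $\{\operatorname{Re}z\ge0\}$ has a resolvent in $L^1(\R_+)$. We use this and \eqref{Pen} for bounded $k$, and a Neumann series for large $k$. We get
\begin{equation}\label{res}
(1+L_k)^{-1}=1+G_k*,\qquad \|G_k\|_{L^1(\R_+)}\le C|k|^{-2}.
\end{equation}
This bound persists if the kernels are changed by at most $c_\mu|k|^{-2}$ in $L^1$, for a small $c_\mu>0$.

\section{Weighted Sobolev bounds}\label{sec3}

Fix $N\ge4$ and $T\ge1$. The vector fields $D=(\na_x,\na_p+t\na_x)$ commute with $\pa_t+p\cdot\na_x$. For $t\in[0,T]$ we set
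\[
\|u\|_t^2=\sum_{|\alpha|\le N}\iint|D^\alpha u|^2\omega^2\,dx\,dp,\qquad \omega=\exp\big((2-t/T)\jb p^{1/2}\big).
\]
The weight decreases in time in order to absorb the magnetic force on fast particles, which is not small.

\begin{lemma}\label{transport}
There is $c_N>0$ with the following property. Assume that on $[0,t_0]\subset[0,T]$
\[
\|\eps A\|_{H^{N+1}}\le1,\qquad \eps^{1/2}(1+\|\na A\|_{H^N})T^{N+2}\le c_N,\qquad \int_0^{t_0}\jb t^{N+1}\|\na\phi\|_{H^N}\,dt\le1 .
\]
Then every solution of $\pa_tu+\{H,u\}=R$ satisfies, for $t\le t_0$,
\[
\|u(t)\|_t\le C_N\Big(\|u(0)\|_0+\int_0^t\|R(s)\|_s\,ds\Big).
\]
If $H=|p|^2/2+\phi$, the same holds with $\omega=e^{4\jb p^{1/2}}$, under the third assumption alone.
\end{lemma}

\begin{proof}
Let $H'=H-|p|^2/2$. We have
\[
\eps|\na K(v)|+|\na^2K(v)-I|\lesssim\min(1,\eps|v|)\le(\eps\jb v)^{1/2},\qquad |\na^iK|\lesssim\eps\quad(i\ge3).
\]
By the chain rule and the algebra property, for each $p$ and $2\le|\alpha|\le N+1$,
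\begin{equation}\label{Hder}
\|\pa_{x,p}^\alpha H'\|_{L^2_x}\lesssim\|\na\phi\|_{H^N}+h_1\jb p^{1/2},\qquad h_1=\eps^{1/2}(1+\|\na A\|_{H^N}).
\end{equation}
The same bound holds for $\|\na_xH'\|_{L^\infty_x}$, since $\na_xH'$ has zero mean in $x$.

The Poisson bracket is unchanged if $\na_p$ is replaced by $\na_p+t\na_x$. Hence, for $|\alpha|\le N$, the commutator $D^\alpha\{H',u\}-\{H',D^\alpha u\}$ is a sum of products $D^{\alpha_1}H'\,D^{\alpha_2}u$ with $|\alpha_1|\ge2$, $|\alpha_2|\ge1$ and $|\alpha_1|+|\alpha_2|\le N+2$. Either $|\alpha_1|\le N-1$ or $|\alpha_2|\le N-2$, so one factor can be put in $L^\infty_x$. For each $p$, the $L^2_x$ norm of the commutator is therefore at most $C\jb t^{N+1}\sum_{|\alpha'|\le N}\|D^{\alpha'}u\|_{L^2_x}$ times the right side of \eqref{Hder}.

Let $\mathcal D=\sum_{|\alpha|\le N}\iint\jb p^{1/2}|D^\alpha u|^2\omega^2$. The Hamiltonian vector field is divergence free and $|\na_p\omega|\lesssim\omega$. Thus
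\[
\frac d{dt}\|u\|_t^2+\frac2T\mathcal D\le C\jb t^{N+1}\big(\|\na\phi\|_{H^N}\|u\|_t^2+h_1\mathcal D\big)+2\|R\|_t\|u\|_t .
\]
For $c_N$ small, the term $h_1\mathcal D$ is absorbed on the left, and Gronwall's lemma concludes. For the last statement, $h_1=0$ and no absorption is needed.
\end{proof}

\section{Penrose stability around a damped solution}\label{sec4}

Let $\bar f$ be $\delta$-damped with $\delta$ small. The difference $\bar f-\mu$ is transported by the flow of \eqref{VP}, with source $-\bar E\cdot\na\mu$. The last statement of Lemma \ref{transport}, with $N+7$ derivatives, gives
\begin{equation}\label{prof}
\sum_{|\alpha|\le N+7}\big\|e^{4\jb p^{1/2}}D^\alpha(\bar f-\mu)\big\|_{L^2}\lesssim\delta\qquad\text{for all }t\ge0 .
\end{equation}
So the Fourier transform in $(x,p)$ of $g(t,x,p)=(\bar f-\mu)(t,x+tp,p)$ satisfies
\[
|\widehat g(t,m,\eta)|\lesssim\delta\jb m^{-N-4}\jb\eta^{-3}.
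\]
The next lemma uses a time weight in the echo kernel, as in \cite[Section 7]{MV}. The weight is adapted to the size of the filaments.

\begin{lemma}\label{linear}
There are $\delta_0,\kappa,C$ depending only on $\mu$ and $N$ such that the following holds for $\delta\le\delta_0$. If $w\in C([0,t_0];H^N_1)$ has mass zero and solves $\pa_tw+p\cdot\na_xw+E[w]\cdot\na_p\bar f=R$, then
\[
\sup_{[0,t_0]}e^{-\kappa\sqrt{\delta t}}\|\rho(w)\|_{H^{N-1}}\le C\Big(\|w(0)\|_Y+\int_0^{t_0}e^{-\kappa\sqrt{\delta t}}\|R\|_Y\,dt\Big).
\]
\end{lemma}

\begin{proof}
We integrate along straight lines, and then in $p$. For $k\ne0$, the coefficients $\rho_k$ of $\rho(w)$ solve
\[
(1+L_k)\rho_k(t)=S_k(t)-\sum_{l\ne0}\frac{k\cdot l}{|l|^2}\int_0^t(t-s)\,\widehat g(s,k-l,kt-ls)\,\rho_l(s)\,ds,
\]
where $|S_k(t)|\le\|w_k(0)\|_{L^1_p}+\int_0^t\|R_k\|_{L^1_p}\,ds$.

Put $\Lambda=\kappa\sqrt\delta$, $m=k-l$ and $r=t-s$. Then $kt-ls=lr+mt$ and $\sqrt t-\sqrt s\ge r/(2\sqrt t)$. We claim that
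\begin{equation}\label{kernel}
\int_0^tr\,e^{-\Lambda r/(2\sqrt t)}\jb{lr+mt}^{-3}\,dr\lesssim1+\Lambda^{-2}.
\end{equation}
This is clear if $m=0$. Let $m\ne0$. Where $|l|r\le t/2$ we have $|lr+mt|\ge t/2$, and this region contributes $O(1)$. Where $|l|r>t/2$, the inequality $e^{-y}\le y^{-2}$ gives
\[
re^{-\Lambda r/(2\sqrt t)}\le\frac{4t}{\Lambda^2r}\le\frac{8|l|}{\Lambda^2},
\]
while $\int_\R\jb{lr+mt}^{-3}dr\lesssim|l|^{-1}$. This proves \eqref{kernel}.

Let $X_k=\jb k^{N-1}\sup_{[0,t_0]}e^{-\Lambda\sqrt t}|\rho_k|$. This sequence is in $\ell^2$, since $\rho(w)$ and $\pa_t\rho(w)$ are integrable in time with values in $H^{N-1}$ when the right side of the lemma is finite. By \eqref{res}, \eqref{kernel} and $|k|\lesssim|l|\jb m$,
\[
X_k\lesssim\jb k^{N-1}\sup_{[0,t_0]}e^{-\Lambda\sqrt t}|S_k|+(\delta+\kappa^{-2})\sum_l\jb{k-l}^{-4}X_l .
\]
Take $\kappa$ large and $\delta_0$ small. Young's inequality absorbs the last term in $\ell^2$, and Minkowski's inequality bounds the first.
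\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{sec5}

In this section $b'$ denotes exponents that depend only on $N$. We choose $b$ much larger than all of them. Since $T^b\le\eps^{-1/2}$, this ensures $\eps^{1/4}T^{b'}\le\eps^{1/8}$.

Let $w=F-\bar f$ and $\cH=K(p-\eps A)-|p|^2/2$. We have $\|w(0)\|_0+\|\eps A(0)\|_{H^{N+1}}\lesssim\eps$. We assume that on $[0,t_0]\subset[0,T]$
\begin{equation}\label{boot1}
\|w(t)\|_t+\|\eps A(t)\|_{H^{N+1}}\le\eps^{1/4},
\end{equation}
and we improve this bound.

\smallskip\noindent\emph{The vector potential.}
By \eqref{prof} and \eqref{boot1}, $\|j\|_{H^N}\lesssim1$. So \eqref{wave} gives $\|A_{\ne}\|_{H^{N+1}}\lesssim T$.

To estimate the mean, let $P(t)=\iint pF$. Then $P(0)=O(\eps)$. Since $\int\rho(F)\na\phi\,dx=0$, equation \eqref{Ham} gives $P'=\eps\sum_i\int j_i\na A_i\,dx=O(\eps T)$. Next, $|\hat v-v|\le\eps^2|v|^3$, so that
\[
a''=\int j\,dx=P-a-\eps\int A_{\ne}\,\rho(F)\,dx+O(\eps^2).
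\]
Thus $a''+a=O(\eps T^2)$, with $a(0)=a'(0)=0$. We conclude that
\begin{equation}\label{Abound}
\|\eps A\|_{H^{N+1}}\lesssim\eps T^3 .
\end{equation}
In particular Lemma \ref{transport} applies. Moreover, the derivatives of $\cH$ of orders $1$ to $N+1$ are bounded in $L^2_x$ by $C\eps T^{b'}\jb p^3$.

\smallskip\noindent\emph{The distribution function.}
Let $X=\sup_{[0,t_0]}e^{-\kappa\sqrt{\delta t}}\|\rho(w)\|_{H^{N-1}}$. We have
\[
\pa_tw+\{H,w\}=-E[w]\cdot\na_p\bar f-\{\cH,\bar f\}.
\]
The field $E[w]$ has one more derivative than $\rho(w)$. So Lemma \ref{transport} and \eqref{prof} give
\begin{equation}\label{wbound}
\|w(t)\|_t\le C_1\jb t^{N+2}e^{\kappa\sqrt{\delta t}}X+C\eps T^{b'},
\end{equation}
where $C_1$ does not depend on $M_0$.

\smallskip\noindent\emph{The density.}
The same equation has the form required in Lemma \ref{linear}, with
\[
R=-(\bar E+E[w])\cdot\na_pw-\{\cH,w\}-\{\cH,\bar f\}.
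\]
The norm $Y$ involves only $N-1$ derivatives and a polynomial weight. Hence
\[
\|R(t)\|_Y\le\big(C_1\delta\jb t^{-N-9}+C\eps^{1/4}T^{b'}\big)\|w(t)\|_t+C\eps T^{b'} .
\]
With \eqref{wbound}, Lemma \ref{linear} gives
\[
X\le(C_2\delta+C\eps^{1/8})X+C\eps T^{b'},
\]
where $C_2$ does not depend on $M_0$. For $\delta_0$ and $\eps_0$ small we deduce $X\lesssim\eps T^{b'}$. Therefore
\[
\|w(t)\|_t\lesssim\eps T^{b'}e^{\kappa\sqrt{\delta T}}\le\eps^{1/2}.
\]
Together with \eqref{Abound}, this improves \eqref{boot1}. The solution thus exists and satisfies these bounds on $[0,T]$. Finally,
\[
(f^\eps-\bar f)(t,x,v)=w(t,x,v+\eps A)+\big(\bar f(t,x,v+\eps A)-\bar f(t,x,v)\big),
\]
and \eqref{main1} follows from \eqref{prof}, \eqref{Abound} and the chain rule. \qed

\section{Beyond \texorpdfstring{$(\log c)^2$}{(log c)\^{}2}: the echo cascade (Proof of Theorem \ref{thm2})}\label{sec6}

The data \eqref{data} depend only on $x_1$, which we now denote by $x$. They are invariant under the reflections in the first and in the third coordinate. By uniqueness, so is the solution. The vector potential is therefore $A(t,x)e_2$, with $A$ scalar, and
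\[
\Box A=\eps j,\qquad A(0)=0,\qquad \eps\pa_tA(0)=-\cE,\qquad F(0)=\bar f_\delta(0),
\]
where $j$ now stands for the second component of the current.

We take $N=4$. We write $\pa_1=\pa_{p_1}$, $\hat p=\na K(p)$ and $K_{ij}=\pa_i\pa_jK(p)$, and we set $\cT=\pa_t+\hat p_1\pa_x$.

\subsection{Set up}

Define
\[
\Psi_0(\eta)=\widehat\psi((\eta-1)e_1),\qquad \beta=\frac\delta2\int\Psi_0\,d\eta,\qquad \tau=\tau(t)=\sqrt{\beta t}.
\]
The function $\Psi_0$ is non-negative and supported in $[0,2]$. We take $\delta_0$ so small that $\beta\le1/4$. The amplification along a chain will be described by
\begin{align*}
Q(z,y)&=\int_z^1\log\frac{y^2z}{s^3}\,ds=(1-z)(3+2\log y)+(1+2z)\log z,\\
\gamma(y)&=\sup_{0<z\le1}Q(z,y).
\end{align*}

\begin{lemma}\label{calc}
Let $y_*=\frac2{11}e^{9/4}=1.725\ldots$ and $\gamma_*=\frac{135}{22}-3\log\frac{11}2=1.022\ldots$. The function $\gamma$ is Lipschitz and vanishes for $y\le1/2$. Moreover $Q(\frac2{11},y_*)=\gamma_*$, and
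\[
\gamma(y)\le\tfrac23y\quad\text{for all }y,\qquad \gamma(y)\le\max\big(0,\gamma_*-0.9(y_*-y)\big)\quad\text{for }y\le y_* .
\]
\end{lemma}

The proof is in Appendix \ref{app}. Let $n$ be a large multiple of $11$, let $\nu$ be an exponent to be chosen, and set
\[
l=2n,\qquad k_*=\tfrac2{11}l,\qquad \tau_*=y_*l,\qquad T=\tau_*^2/\beta,\qquad \vartheta=T^{-\nu}.
\]
We take $\cE=\cE^\flat+h\cos(nx)$, in one of the following two cases. In each case $\sigma$ measures the size of $\eps A$.
\begin{enumerate}
\item[(a)] $q=0$, $\cE^\flat\in\cX$ is a fixed trigonometric polynomial, $h=e^{-n/20}$, and $\sigma=\eps$.
\item[(b)] $q\ge1$, $\cE^\flat=0$, $h=\theta\eps^q$ for some $\theta\in[e^{-12},1]$, and $\sigma=\eps h$.
\end{enumerate}
The speed of light is tied to $n$ by the relation
\begin{equation}\label{tie}
s_*:=\eps^2h^2/4=\vartheta e^{-\gamma_*l}.
\end{equation}
We have $(\gamma_*-\frac1{20})/y_*>0.56$. So in both cases, for $n$ large,
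\begin{equation}\label{sizes}
\sigma^2\le4\vartheta e^{-0.56\tau_*},\qquad 0.97\,n\le(q+1)\log c\le1.03\,n .
\end{equation}
In particular $\eps$ is smaller than any power of $1/T$.

\begin{prop}\label{key}
There is $\nu$, depending only on $q$, such that the following holds when $n$ is large enough in terms of $\delta$, $q$ and $\cE^\flat$. The solution exists on $[0,T]$, and $|\rho(F)_{k_*}(T)|\ge\vartheta/200$.
\end{prop}

From now on, constants may depend on $\delta$, $q$ and $\cE^\flat$. The notations $X\lesssim_TX'$ and $X=O_T(X')$ mean $|X|\le CT^bX'$, with an exponent $b$ that depends \emph{only on $q$}. Finitely many such exponents occur, and none depends on $\nu$. We fix $\nu$ so that $T^b\vartheta^{1/2}\le T^{-1}$ for all of them.

The perturbation will be bounded by the non-decreasing function
\[
\Theta(t)=\vartheta\exp\big(-0.9\min(\tau_*-\tau,\,0.6\tau_*)\big).
\]
The amplification between times $s$ and $t$ will be bounded by
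\[
\cG(t,s)=\exp\min\big(\tfrac32(\tau(t)-\tau(s)),\ \tfrac23\tau(t)\big).
\]

\begin{lemma}\label{envelope}
For $0\le s\le t\le T$,
\begin{gather}
s_*e^{l\gamma(\tau/l)}\le\Theta(t),\qquad \sigma^2\le4e^{-0.02\tau_*}\Theta(t),\label{env1}\\
\cG(t,s)\,\Theta(s)(\Theta(s)+\sigma)\le3\vartheta^{1/2}\Theta(t).\label{env2}
\end{gather}
\end{lemma}

\begin{proof}
The bounds \eqref{env1} follow from Lemma \ref{calc}, \eqref{tie}, \eqref{sizes} and $\gamma_*/y_*>0.54$. For \eqref{env2}, we first show that
\begin{equation}\label{env3}
\cG(t,s)\Theta(s)\le e^{4\tau_*/15}\Theta(t).
\end{equation}
If $\tau(s)\ge0.4\tau_*$, put $d=\tau(t)-\tau(s)$. The logarithm of $\cG(t,s)\Theta(s)/\Theta(t)$ is then at most
\[
\min(\tfrac32d,\tfrac23\tau_*)-0.9d\le\tfrac4{15}\tau_* .
\]
If $\tau(s)<0.4\tau_*$, it is at most $\frac23\tau-0.9(\tau-0.4\tau_*)_+\le\frac4{15}\tau_*$. This proves \eqref{env3}.

Now $4/15<0.27$ and $\sigma\le2\vartheta^{1/2}e^{-0.28\tau_*}$, so \eqref{env3} handles the term $\sigma\Theta(s)$. It also handles $\Theta(s)^2$ when $\tau(s)\le0.7\tau_*$, because then $\Theta(s)\le\vartheta e^{-0.27\tau_*}$. When $\tau(s)>0.7\tau_*$, we have $\cG(t,s)\Theta(s)^2\le\Theta(t)^2$, since $3/2<2\times0.9$.
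\end{proof}

\subsection{The closed equation for the density}

We linearize around the relativistic version of \eqref{fbar},
\[
\bar F=\mu_\delta(p)+\delta\psi(p)\cos(x-p_1-t\hat p_1),\qquad \cT\bar F=0 .
\]
For $G=1$ or $G=K_{11}$, let
\[
\Psi_G(\eta)=\int G\psi\,e^{ip_1-i\eta\hat p_1}\,dp,\qquad M_\eps(\eta)=\int K_{11}\mu_\delta\,e^{-i\eta\hat p_1}\,dp .
\]

\begin{lemma}\label{osc}
We have $\Psi_G=\Psi_0+O(\eps^2)$ on $[0,2]$. For every $M$, $|\Psi_G|\le C_M\eps^M$ outside $(0,2)$. Moreover $\int_0^\infty\eta\,|M_\eps(\eta)-\widehat{\mu_\delta}(\eta e_1)|\,d\eta\to0$ as $\eps\to0$.
\end{lemma}

\begin{proof}
We have $\pa_1\hat p_1=K_{11}\ge\jb p^{-3}$. Integrating by parts in $p_1$ gives $|\Psi_G|+|M_\eps|\le C_M\jb\eta^{-M}$, uniformly in $\eps\le1$. The last claim follows by dominated convergence, and the second claim follows for $|\eta|\ge1/\eps$.

For $|\eta|\le1/\eps$, expand $Ge^{-i\eta\hat p_1}$ in powers of $\eps^2$. The remainder of order $M$ is $O(\eps^{2M}\jb\eta^M\jb p^{3M})$. Each coefficient is $e^{-i\eta p_1}$ times a polynomial in $(\eta,p)$. Its integral against $\psi e^{ip_1}$ is a combination of derivatives of $\widehat\psi$ at $(\eta-1)e_1$, and these vanish for $\eta\notin(0,2)$.
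\end{proof}

In particular $\rho(\bar F)-1$, which involves only the modes $\pm1$ and the value $\Psi_1(-t)$, is $O(\eps^M)$. We fix $M=3q+3$, so that $\eps^M\lesssim\sigma^3$.

Suppose that $u$ has mass zero and solves
\begin{equation}\label{lin}
\cT u+(E[u]-\pa_xV)\,\pa_1\bar F=R,\qquad u(0)=0,
\end{equation}
where $V(x)$ is a given potential. Put $r=\rho(u)-\pa_x^2V$. The field $E[u]-\pa_xV$ has Fourier coefficients $r_k/(ik)$. We apply Duhamel's formula, integrate in $p$, and integrate by parts in $p_1$. For $k\ge1$ this gives
\begin{equation}\label{volt}
r_k(t)+\sum_{i\ge1}\frac ki\int_0^t(t-s)\,r_i(s)\int K_{11}e^{-ik(t-s)\hat p_1}\bar F_{k-i}(s,p)\,dp\,ds=k^2V_k+S_k[R](t),
\end{equation}
where
\[
S_k[R](t)=\int_0^t\int e^{-ik(t-s)\hat p_1}R_k(s,p)\,dp\,ds .
\]
Only $i=k$ and $i=k\pm1$ contribute. For these three values, the integral in $p$ equals
\[
M_\eps(k(t-s)),\qquad \tfrac\delta2\Psi_{K_{11}}\big(kt-(k+1)s\big),\qquad \tfrac\delta2\Psi_{K_{11}}\big((k-1)s-kt\big),
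\]
respectively. The last argument is non-positive, so the last quantity is $O(\eps^M)$.

Let $\Psi=\mathbf 1_{[0,2]}\Psi_{K_{11}}$, and let $L_k^\eps$ be the convolution with $tM_\eps(kt)$. By Lemma \ref{osc}, the bound \eqref{res} holds for $L_k^\eps$ when $\delta_0$ and $\eps$ are small. Thus \eqref{volt} is the triangular system
\begin{equation}\label{model}
(1+L_k^\eps)r_k(t)+\frac\delta2\,\frac k{k+1}\int_0^t(t-s)\,\Psi\big(kt-(k+1)s\big)\,r_{k+1}(s)\,ds=S_k(t),\qquad k\ge1,
\end{equation}
with source
\begin{equation}\label{source}
S_k=k^2V_k+S_k[R]+O\Big(\sigma^3T^2\max_{\pm}\sup_{[0,t]}|r_{k\pm1}|\Big).
\end{equation}

\subsection{Amplification along the chain}

\begin{lemma}\label{chain}
Let $(r_k)_{k\ge1}$ solve \eqref{model} on $[0,t_0]\subset[0,T]$ and be bounded uniformly in $k$ and $t$.
\begin{enumerate}
\item[(i)] Suppose that $S_k=0$ for $k\ne l'$ and $|S_{l'}|\le1$, where $l'\le2l$. Then $r_k=0$ for $k>l'$, and $|r_k(t)|\lesssim\min\big(e^{l'\gamma(\tau/l')},T^{l'}\big)$.
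\item[(ii)] Suppose that $t_0=T$, $S_l\equiv1$ and $S_k=0$ for $k\ne l$. Then $|r_{k_*}(T)|\ge(1-O(1/l))(2/11)^3e^{\gamma_*l}$.
\item[(iii)] Suppose that $|S_k(t)|\le b_k\Theta(t)(\Theta(t)+\sigma)$. Then $\|k^3r_k(t)\|_{\ell^2}\lesssim T\vartheta^{1/2}\Theta(t)\|k^3b_k\|_{\ell^2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\zeta=kt$ and substitute $(k+1)s=\zeta-\xi$. The integral term in \eqref{model} becomes
\begin{equation}\label{echo}
\frac\delta{2(k+1)^3}\int_0^{\min(2,\zeta)}(\zeta+k\xi)\,\Psi(\xi)\,r_{k+1}\Big(\frac{\zeta-\xi}{k+1}\Big)\,d\xi .
\end{equation}
Let $r_k^*(t)=\sup_{[0,t]}|r_k|$, define $S_k^*$ in the same way, and let $\beta'=\frac\delta2\|\Psi\|_{L^1}=\beta(1+O(\eps^2))$. By \eqref{res},
\[
r_k^*(t)\le(1+Ck^{-2})\Big[S_k^*(t)+\frac{\beta'(kt+2k)}{(k+1)^3}\,r_{k+1}^*\Big(\frac{kt}{k+1}\Big)\Big].
\]
We iterate this inequality, keeping the product $kt$ fixed. The product of the factors $1+Ck^{-2}$ converges. The remainder tends to zero because $r$ is bounded. Hence
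\begin{equation}\label{iter}
r_k^*(t)\lesssim\sum_{m\ge k}\Pi(k,m,t)\,S_m^*(kt/m),\qquad \Pi(k,m,t)=\prod_{i=k+1}^m\frac{\beta'(kt+2i)}{i^3}.
\end{equation}

In this product, the factors with $i>2\tau$ are at most $(1+C\eps^2)(1/4+\beta/2)\le1/2$. There are at most $2\tau$ other factors, and each is at most $(1+C\eps^2)(1+4\beta/\tau)\tau^2k/i^3$. Let $m'=\min(m,\max(k,\lfloor2\tau\rfloor))$. Comparing a sum with an integral, we get
\begin{equation}\label{prod}
\Pi(k,m,t)\lesssim2^{m'-m}\exp\int_k^{m'}\log\frac{\tau^2k}{i^3}\,di=2^{m'-m}\exp\Big(m'Q\big(\tfrac k{m'},\tfrac\tau{m'}\big)\Big).
\end{equation}

\smallskip\noindent\emph{Proof of (i).}
The vanishing of $r_k$ and the bound $T^{l'}$ are immediate from \eqref{iter}. If $\tau\ge l'/2$, then $m'=l'$ for $m=l'$, and \eqref{prod} gives the other bound. If $\tau<l'/2$, we use that $\Pi$ increases with $t$ and that $\gamma(1/2)=0$.

\smallskip\noindent\emph{Proof of (iii).}
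The exponent in \eqref{prod} is at most $m'\gamma(\tau/m')\le\frac23\tau$. To bound it in a second way, put $\tau_i=\tau\sqrt{k/i}=\tau(kt/i)$. Since $\log y\le y/e$,
\[
\log\frac{\tau^2k}{i^3}=2\log\frac{\tau_i}i\le\frac2e\,\frac{\tau_i}i=-\frac4e\,\frac{d\tau_i}{di}.
\]
As $4/e<3/2$, the exponent is also at most $\frac32(\tau-\tau_{m'})\le\frac32(\tau-\tau_m)$. Therefore
\[
\Pi(k,m,t)\lesssim2^{-(m-k-2\tau)_+}\,\cG(t,kt/m).
\]
By \eqref{iter} and \eqref{env2},
\[
|r_k(t)|\lesssim\vartheta^{1/2}\Theta(t)\sum_{m\ge k}2^{-(m-k-2\tau)_+}b_m ,
\]
and Young's inequality concludes.

\smallskip\noindent\emph{Proof of (ii).}
Let $\eta=k_*T$, so that $\eta\gtrsim l^3$. For $k_*\le k\le l$ and $0\le\zeta\le\eta$, define
\[
\Pi_k=\prod_{i=k+1}^l\frac{\beta\eta}{i^3},\qquad X_k(\zeta)=(-1)^{l-k}\frac{r_k(\zeta/k)}{\Pi_k}.
\]
By \eqref{iter}, $|X_k|\lesssim1$. The kernel of $L_k^\eps$ has $L^1$ norm $O(l^{-2})$, so $X_l=1+O(l^{-2})$. For $k<l$ and $\eta-2l\le\zeta\le\eta$, we have $\zeta+k\xi=\eta(1+O(l^{-2}))$ in \eqref{echo}. Hence
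\[
X_k(\zeta)=\Big(\int\Psi_0\Big)^{-1}\int_0^2X_{k+1}(\zeta-\xi)\Psi_0(\xi)\,d\xi+O(l^{-2}).
\]
The right side is an average, because $\Psi_0\ge0$. After $l-k_*$ steps we obtain $X_{k_*}(\eta)=1+O(1/l)$.

Finally, $\beta\eta=\tau_*^2k_*$. Comparing again a sum with an integral,
\[
\Pi_{k_*}\ge(k_*/l)^3e^{lQ(2/11,\,y_*)}=(2/11)^3e^{\gamma_*l}.\qedhere
\]
\end{proof}

\subsection{The light wave and its mean force}

For a potential $A$, let $w[A]$ be the linear response, defined by
\[
\cT w[A]=\{\eps A\hat p_2,\bar F\},\qquad w[A](0)=0 .
\]
It is odd in $p_2$. The associated current is
\[
\jl[A]=\int\hat p_2\,w[A]\,dp-\eps A\int K_{22}\bar F\,dp .
\]
We start from the free wave
\[
A^{(0)}=-\sum_{k\ge1}\frac{\cE_k}k\sin(kt/\eps)\cos(kx).
\]
For $0\le i<q$ we solve $\Box A^{(i+1)}=\eps\jl[A^{(i)}]$ with zero data. We then set
\[
\Aa=\sum_{i=0}^qA^{(i)},\qquad \wa=w[\Aa].
\]
In case (a), $\Aa=A^{(0)}$. In case (b), the maps $w[\cdot]$ and $\jl[\cdot]$ shift frequencies by at most one, so $A^{(i)}$ involves only the modes $k$ with $\big||k|-n\big|\le i$. In both cases $\Aa$ has mean zero.

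All these functions are trigonometric polynomials in $x$ of degree $O(n)$. The following bounds hold in every fixed Sobolev norm, with the weight $e^{3\jb p^{1/2}}$ where relevant:
\begin{equation}\label{app1}
\begin{gathered}
\eps A^{(i)}=O_T(\eps^i\sigma),\qquad \jl[A^{(q)}]=O_T(\eps^q\sigma),\\
\wa=O_T(\eps\sigma),\qquad \int\jl[\Aa]\,dx=O_T(\sigma^2).
\end{gathered}
\end{equation}
Indeed, Duhamel's formula shows that $w[A]$ and $\jl[A]$ are $O_T$ of the size of $\eps A$. The first two bounds then follow from the wave estimate, by induction. In Duhamel's formula for $w[A^{(0)}]$ we can integrate the factors $\sin(ks/\eps)$ by parts, which gains a factor $\eps$. This gives the third bound. The last integral vanishes in case (b). In case (a) we use the third bound, together with $\int K_{22}\bar F\,dp=1+O(\eps^2)$ and $\int A^{(0)}dx=0$.

The terms of the Vlasov equation that are quadratic in the wave are
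\[
R^{(2)}=-\{\tfrac12\eps^2\Aa^2K_{22},\bar F\}+\{\eps\Aa\hat p_2,\wa\}.
\]
Let $V(x)$ be the time average of $\frac12(\eps A^{(0)})^2$. This is the ponderomotive potential:
\[
V=\frac{\eps^2}4\sum_{k\ge1}\frac{\cE_k^2}{k^2}\cos^2(kx),\qquad (2k)^2V_{2k}=\frac{\eps^2\cE_k^2}4 .
\]
In particular $l^2V_l=s_*$ for $n$ large. Its other non-zero modes come from $\cE^\flat$.

\begin{lemma}\label{force}
We have $R^{(2)}=\pa_xV\,\pa_1\bar F+R^{\rm osc}$, where $S_k[R^{\rm osc}]=O_T(\eps\sigma^2)$ and $S_k[R^{\rm osc}]=0$ for $k>2l$. In case (b), $S_k[R^{\rm osc}]=0$ unless $k\le2q+1$ or $|k-l|\le2q+1$.
\end{lemma}

\begin{proof}
By \eqref{app1} and $K_{22}=1+O(\eps^2|p|^2)$,
\[
R^{(2)}=\tfrac12\pa_x(\eps A^{(0)})^2\,\pa_1\bar F+O_T(\eps\sigma^2).
\]
The time frequencies of $\frac12(\eps A^{(0)})^2-V$ are non-zero integer multiples of $1/\eps$. This function therefore equals $\eps\pa_tV^{\rm osc}$ with $V^{\rm osc}=O_T(\sigma^2)$. One integration by parts in time, in the definition of $S_k$, gives the bound. The statements on the support follow from the description of the modes of $\Aa$ and $\wa$.
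\end{proof}

\subsection{The bootstrap argument}

Write
\[
F=\bar F+\wa+u,\qquad A=\Aa+\tA,\qquad \cH=K(p-\eps Ae_2)-K(p),\qquad E=-\pa_x\phi .
\]
Both $u$ and $\tA$ have zero initial data. Since $\wa$ is odd in $p_2$, we have $\rho(\wa)=0$, and so $E=E[u]+O(\sigma^3)$. Let
\[
W(t)=\sup_{s\le t}\|u(s)\|_s,\qquad Z(t)=\sup_{[0,t]}\|\eps\tA\|_{H^5},\qquad Z_{\ne}(t)=\sup_{[0,t]}\|\eps\tA_{\ne}\|_{H^5}.
\]
We assume that on $[0,t_0]\subset[0,T]$
\begin{equation}\label{boot2}
\|\rho(u)(t)\|_{H^3}\le T^2\Theta(t),\qquad W+Z\le\vartheta^{1/2},
\end{equation}
and we improve these bounds. Under \eqref{boot2} we have $\|j\|_{H^4}\lesssim1$, so $\|\pa_xA\|_{H^4}\lesssim T$ by \eqref{wave}. Lemma \ref{transport} therefore applies.

\smallskip\noindent\emph{The vector potential.}
We expand $j=\int\pa_2K(p-\eps Ae_2)F\,dp$ in powers of $\eps A$. Since $\int\hat p_2\bar F\,dp=0$, we find, in $H^4$,
\begin{equation}\label{current}
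j-\jl[\Aa]=-\eps\tA\int K_{22}\bar F\,dp+O_T(W+\sigma^2+Z^2).
\end{equation}
By construction,
\[
\Box\tA=\eps\big(j-\jl[\Aa]\big)+\eps\jl[A^{(q)}].
\]
As $\eps^{q+1}\lesssim\sigma$, the wave estimate and \eqref{app1} give $Z_{\ne}\lesssim_T\eps(W+Z)+\sigma^2$.

The mean $a=\eps\int\tA\,dx$ solves $a''=\int j\,dx$. By \eqref{current} and \eqref{app1},
\[
a''+\Big(\int K_{22}\mu_\delta\,dp\Big)a=O_T(Z_{\ne}+W+\sigma^2+Z^2).
\]
The coefficient of $a$ is a constant close to one. We integrate this equation and absorb the small terms, using \eqref{boot2}. This yields
\begin{equation}\label{Z}
Z\lesssim_TW+\sigma^2,\qquad Z_{\ne}\lesssim_T\eps W+\sigma^2 .
\end{equation}

\smallskip\noindent\emph{The distribution function.}
By \eqref{Ham} and the equation for $\wa$,
\begin{equation}\label{ueq}
\pa_tu+\{H,u\}=-E\,\pa_1(\bar F+\wa)-\{\cH+\eps\Aa\hat p_2,\bar F\}-\{\cH,\wa\}.
\end{equation}
Taylor's formula gives the following bounds. They hold in $L^2_x$ with five derivatives, up to powers of $\jb p$:
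\begin{equation}\label{taylor}
\begin{gathered}
\cH=O_T(\sigma+Z),\qquad \cH+\eps\Aa\hat p_2=-\eps\tA\hat p_2+O_T(\sigma^2+Z^2),\\
\cH':=\cH+\eps A\hat p_2-\tfrac12\eps^2\Aa^2K_{22}=O_T\big((\sigma+Z)(Z+\sigma^2)\big).
\end{gathered}
\end{equation}
The mean of $\eps\tA$ contributes $aK_{12}\pa_x\bar F$ to $\{\eps\tA\hat p_2,\bar F\}$, and $K_{12}=O(\eps^2|p|^2)$. Hence Lemma \ref{transport} gives
\[
W(t)\lesssim_T\sup_{[0,t]}\|\rho(u)\|_{H^3}+\sigma^2+Z_{\ne}+\eps^2Z+Z^2 .
\]
We insert \eqref{Z} and absorb the terms $\eps W$ and $\vartheta^{1/2}W$. With \eqref{boot2} and \eqref{env1}, we obtain
\begin{equation}\label{W}
W(t)+Z(t)\lesssim_T\Theta(t).
\end{equation}
Since $\Theta\le\vartheta$, this improves the second bound in \eqref{boot2}.

\smallskip\noindent\emph{The density.}
Equation \eqref{ueq} can be rewritten in the form \eqref{lin}, with the ponderomotive potential $V$ and
\[
R=R^{\rm osc}+\{\eps\tA\hat p_2,\bar F\}+R^{(3)},
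\]
where
\[
R^{(3)}=-E\,\pa_1(u+\wa)-(E-E[u])\,\pa_1\bar F-\{\cH,u\}-\{\cH',\bar F\}-\{\cH+\eps\Aa\hat p_2,\wa\}.
\]
The term $\{\eps\tA\hat p_2,\bar F\}$ is odd in $p_2$, so it does not contribute to $S_k[R]$. By \eqref{app1}, \eqref{taylor}, \eqref{W} and \eqref{env1},
\begin{equation}\label{R3}
\|R^{(3)}(t)\|_Y\lesssim_T\Theta(t)(\Theta(t)+\sigma).
\end{equation}

Thus $r=\rho(u)-\pa_x^2V$ solves \eqref{model} with the source \eqref{source}. We split this source into four parts, and we split $r$ accordingly. The first three parts involve finitely many modes. For them, \eqref{model} is solved by descending induction on $k$. The fourth part of $r$ is defined as the difference, and it is bounded.

\begin{enumerate}
\item \emph{The signal}, $S_l\equiv s_*$. Call its response $r^{\rm sig}$. By Lemma \ref{chain}(i) and \eqref{env1},
\[
\|k^3r_k^{\rm sig}(t)\|_{\ell^2}\lesssim l^{7/2}\Theta(t)\lesssim T^{7/4}\Theta(t).
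\]

\item \emph{Low modes.} These are the modes of $V$ due to $\cE^\flat$ in case (a), and the modes $k\le2q+1$ of $S_k[R^{\rm osc}]$ in case (b). They are bounded independently of $n$, and their sources are $O_T(\sigma^2)$. By Lemma \ref{chain}(i), the response is at most $\sigma^2$ times a fixed power of $T$, which may depend on $\cE^\flat$. Because of the factor $e^{-0.02\tau_*}$ in \eqref{env1}, it is $O(\Theta(t)/T)$.

\item \emph{Modes near $l$.} These are the modes $l'$ of $S_k[R^{\rm osc}]$ with $|l'-l|\le2q+1$, in case (b). There $\sigma^2=4s_*$, so the sources are $O_T(\eps s_*)$. Since $\gamma$ is Lipschitz, $l'\gamma(\tau/l')=l\gamma(\tau/l)+O(1)$. By Lemma \ref{chain}(i) and \eqref{env1}, the response is $O_T(\eps\Theta(t))$.

\item \emph{The rest.} It consists of $S_k[R^{(3)}]$, the error term in \eqref{source}, and, in case (a), $S_k[R^{\rm osc}]=O_T(\sigma^3)$. Each of these satisfies the hypothesis of Lemma \ref{chain}(iii) with $\|k^3b_k\|_{\ell^2}\lesssim_T1$. For the first, take
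\[
b_k=\int_0^{t_0}\frac{\|R^{(3)}_k\|_{L^1_p}}{\Theta(\Theta+\sigma)}\,ds ,
\]
and use \eqref{R3} and Minkowski's inequality. For the other two, use $\sigma^3\lesssim\sigma\Theta$ and $|r_k|\lesssim k^{-4}$; the latter follows from \eqref{boot2}. The response is $O_T(\vartheta^{1/2}\Theta(t))$.
\end{enumerate}

By the choice of $\nu$, we have shown that
\begin{equation}\label{final}
\|k^3(r_k-r_k^{\rm sig})(t)\|_{\ell^2}\lesssim\Theta(t)/T\qquad\text{on }[0,t_0].
\end{equation}
The function $r$ is real, so its modes $k\ge1$ determine it. Also $\|\pa_x^2V\|_{H^3}\lesssim l^3\Theta(t)$. Hence $\|\rho(u)(t)\|_{H^3}\lesssim T^{7/4}\Theta(t)$, which improves the first bound in \eqref{boot2} for $n$ large. The solution therefore exists on $[0,T]$, and \eqref{final} holds with $t_0=T$.

For $n$ large, neither $V$ nor $\bar F$ has a mode at $k_*$. So $\rho(F)_{k_*}=r_{k_*}$. By Lemma \ref{chain}(ii), \eqref{tie} and \eqref{final},
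\[
|\rho(F)_{k_*}(T)|\ge\big((2/11)^3-o(1)\big)\vartheta\ge\vartheta/200 .
\]
This proves Proposition \ref{key}. \qed

\subsection{Conclusion}

By \eqref{sizes},
\[
T\le13(q+1)^2\beta^{-1}(\log c)^2,\qquad k_*\ge\tfrac13\log c,\qquad n\le2(q+1)\log c .
\]
Set $C_0=26/\int\Psi_0$ and $\nu_q=2\nu+1$. Then $\vartheta/200>(\log c)^{-\nu_q}$ for $n$ large. The pairs $(\cE,c)$ of Proposition \ref{key} are thus $q$-unstable.

To prove (ii), fix a large $c$. In case (b), relation \eqref{tie} reads
\[
\theta=2c^{q+1}T^{-\nu/2}e^{-\gamma_*n}.
\]
When $n$ increases by $11$, the right side is multiplied by $e^{-11\gamma_*}(1+o(1))$, and $11\gamma_*<12$. So some large multiple $n$ of $11$ gives $\theta\in[e^{-12},1]$. This proves (ii).

To prove (i), let $\mathcal O_m$ be the set of $\cE\in\cX$ such that $(\cE,c)$ is $0$-unstable for some $c\ge m$. This set is open, by continuous dependence on the data at fixed $c$. Trigonometric polynomials are dense in $\cX$, and $e^{-n/20}\cos(nx)\to0$ in $\cX$. Hence case (a) shows that $\mathcal O_m$ is dense. By Baire's theorem, $\bigcap_m\mathcal O_m$ is a dense residual set. The proof of Theorem \ref{thm2} is complete. \qed

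\appendix
\section{The amplification rate (Proof of Lemma \ref{calc})}\label{app}

We have $Q(1,y)=0$, $Q(z,y)\to-\infty$ as $z\to0$, and
\[
\pa_zQ=z^{-1}+2\log z-1-2\log y .
\]
The function $z^{-1}+2\log z$ decreases on $(0,\frac12]$ and increases on $[\frac12,1]$. So $\gamma(y)=0$ for $y\le y_0=\frac12e^{1/2}$.

For $y>y_0$, the function $Q(\cdot,y)$ has exactly one interior local maximum, at a point $z=1/(1+u)$ with $u>1$. Let $\gamma_1(y)$ be its value, so that $\gamma=\max(0,\gamma_1)$. In terms of $u$,
\[
y=\frac{e^{u/2}}{1+u},\qquad \gamma_1=\frac{u(u+3)}{1+u}-3\log(1+u),\qquad \frac{d\gamma_1}{dy}=\pa_yQ=2ue^{-u/2}.
\]
Here $y$ increases with $u$. At $u=1$ we have $\gamma_1=2-3\log2<0$, so $\gamma$ is continuous, and it is Lipschitz with constant $4/e$.

The value $u=9/2$ gives $z=2/11$, $y=y_*$ and $\gamma_1=\gamma_*$. The function $2ue^{-u/2}$ increases on $[1,2]$ and decreases afterwards. On $[1,9/2]$ it is at least $9e^{-9/4}>0.94$. This proves the bound for $y\le y_*$.

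Finally, $\gamma_1-\frac23y$ is largest at the unique $u_0>2$ such that $e^{u_0/2}=3u_0$. At that point $y=3u_0/(1+u_0)$, and
\[
\gamma_1-\tfrac23y=u_0-3\log(1+u_0).
\]
Since $e^{2.85}>17.2>3\times5.7$, we have $u_0<5.7$. The function $u-3\log(1+u)$ increases for $u>2$, and $3\log6.7>5.706$. So the maximum is negative, and $\gamma(y)\le\frac23y$. \qed

\end{document}
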